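\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cl}[thm]{Claim}
\newtheorem{Question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Does the difference of two typical regular Cantor sets contain an interval?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Palis conjectured that the arithmetic difference of a typical pair of regular Cantor sets is either Lebesgue null or contains an interval. Moreira and Yoccoz proved this for an open and dense set of $C^\infty$ pairs. We prove it for almost every pair. Namely, if the two dimensions add up to more than one, then Lebesgue almost every small polynomial perturbation of one system, of high enough degree, produces stable intersections. This gives the conjecture on an open, dense and prevalent set in class $C^k$, $3\le k\le\infty$, and in the real-analytic class. We also prove the affine form of the conjecture when one of the sets is self-similar with small positive ratios. The proofs rest on perturbations that change the gaps of a Cantor set but not the derivative on it.
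\end{abstract}

\section{Introduction}

Fix $0<\alpha\le1$. A \emph{regular Cantor system} $\Phi=\{f_e\}$ consists of a finite directed graph, a compact interval $J_a$ for each vertex $a$, and a $C^{1+\alpha}$ map $f_e:J_b\to\operatorname{int}J_a$ with $0<|f_e'|<1$ for each edge $e$ from $a$ to $b$. The graph must be strongly connected and aperiodic, with at least two edges. The intervals $J_a$ must be pairwise disjoint, and so must the images of the $f_e$. The attractor $X_\Phi$, that is, the non-empty compact set with
$$X_\Phi=\bigcup_{e:a\to b}f_e(X_\Phi\cap J_b),$$
is a \emph{regular Cantor set}. These are the Cantor sets defined by expanding Markov maps; see Palis--Takens \cite{PT}. With one vertex, $\Phi$ is an iterated function system (IFS). We call $\Phi$ \emph{affine} if every $f_e$ is affine, and we write $\dim$ for Hausdorff dimension.

If $X,Y$ are regular Cantor sets with $\dim X+\dim Y<1$, then $X-Y$ is Lebesgue null. In his study of homoclinic bifurcations, Palis \cite{Pa} conjectured that for typical pairs $X-Y$ is either null or contains an interval. We consider the measure-theoretic, analytic and affine forms of this problem.

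\begin{Question}\label{Q}
Suppose that $\dim X+\dim Y>1$. Does $X-Y$ contain an interval for almost every such pair? Does this hold, at least on a dense set, within the real-analytic or the affine systems?
\end{Question}

The closest earlier result is the theorem of Moreira--Yoccoz \cite{MY}: among $C^\infty$ pairs with $\dim X+\dim Y>1$, an open and dense set has stable intersections. Their perturbations live on a scale that shrinks with the size of the perturbation. They therefore give neither a statement of full measure nor density in the analytic topology. In parametrized families, transversality shows that the sum has \emph{positive measure} for almost every parameter \cite{So,DGS}. Passing from positive measure to an interval is a separate difficulty; see Banaji--Yu \cite{BY} for a recent instance. Indeed, there are smooth regular Cantor sets whose difference is a Cantor set of positive measure \cite{Sa,BMPV}. Intervals do appear for Cantor sets built with fresh randomness at every step \cite{DS,SS}, but these are not regular. For homogeneous affine sets, Takahashi \cite{Ta} obtained intervals after perturbations that have more freedom than the affine conjecture allows. To our knowledge, all parts of Question \ref{Q} have remained open.

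To state our results, let $h,k$ be $C^{1+\alpha}$ embeddings into $\R$ of the intervals of two systems $\Phi,\Psi$. We say that $h(X_\Phi)$ and $k(X_\Psi)$ \emph{intersect stably} if for every $M$ there is $\eps>0$ such that
$$\tilde h(X_{\tilde\Phi})\cap\tilde k(X_{\tilde\Psi})\ne\emptyset$$
whenever $(\tilde\Phi,\tilde\Psi,\tilde h,\tilde k)$ is $\eps$-close to $(\Phi,\Psi,h,k)$ in $C^1$ and its derivatives have $\alpha$-H\"older constants at most $M$. Some such bound is needed, since there are no $C^1$-stable intersections \cite{Mo}. The pair $(\Phi,\Psi)$ has \emph{property} (SI) if, for all $h$ and $k$, the $x$ for which $h(X_\Phi)$ and $k(X_\Psi)+x$ intersect stably are dense in $h(X_\Phi)-k(X_\Psi)$. In that case $X_\Phi+sX_\Psi$ is the closure of its interior for \emph{every} $s\ne0$.

For a tuple of functions $P=(P_e)$ write $\Phi+P=\{f_e+P_e\}$. Our main result is the following.

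\begin{thm}\label{A}
Let $\Phi$ be of class $C^3$ and $\Psi$ of class $C^{1+\alpha}$, with $\dim X_\Phi+\dim X_\Psi>1$. There are a $C^3$ neighbourhood $\mathcal N$ of $\Phi$, a $C^{1+\alpha}$ neighbourhood $\mathcal N'$ of $\Psi$, and a finite-dimensional space $V$ of perturbations with the following property. For every $(\Phi_1,\Psi_1)\in\mathcal N\times\mathcal N'$, the pair $(\Phi_1+P,\Psi_1)$ has property (SI) for Lebesgue almost every $P\in V$ with $\Phi_1+P\in\mathcal N$. One may take for $V$ either of the following:
\begin{enumerate}[a.]
\item the tuples of polynomials of degree at most $D$, for any large enough $D$;
\item a space of $C^\infty$ tuples whose derivatives vanish near the attractor of every system in $\mathcal N$.
\end{enumerate}
\end{thm}

Only one of the two systems is perturbed, and no non-linearity is assumed. In part b.\ the derivative on the attractor does not change at all.

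In infinite dimensions we understand ``almost every'' as in Hunt--Sauer--Yorke \cite{HSY}. A Borel subset of a complete metric linear space is \emph{shy} if some compactly supported probability measure vanishes on all of its translates. The complement of a shy set is called prevalent.

\begin{cor}\label{B}
Fix two graphs and their intervals. Consider the pairs of systems of class $C^k$, where $k\in\{3,4,\dots,\infty\}$, or the pairs whose maps are holomorphic in the complex $\eta$-neighbourhoods of their domains and continuous up to the boundary, with the supremum norm. In each of these spaces there is an open set, with shy complement and hence dense, on which $X_\Phi-X_\Psi$ is either null or contains an interval.
\end{cor}

Our second theorem stays inside the affine class, with a fixed number of maps.

\begin{thm}\label{C}
For every $0<\gamma\le1$ there is $\lambda_0>0$ such that the following holds. Let $\lambda_1,\dots,\lambda_m\in(0,\lambda_0]$, let $\sum_i\lambda_i^\kappa=1$, and let $\Psi$ be an affine system with $\kappa+\dim X_\Psi\ge1+\gamma$. Then for Lebesgue almost every $t\in\R^m$ such that the maps $y\mapsto\lambda_iy+t_i$ send $[0,1]$ to disjoint subintervals of $(0,1)$, this IFS and $\Psi$ have property (SI).
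\end{thm}

The starting point is the key construction of Algom--Ben Ovadia--Rodriguez Hertz--Shannon \cite{ABRS}. They prescribe the proportions of the gaps of a smooth IFS, word by word, by adding bumps to the derivative inside the gaps, while the derivative on the attractor stays fixed. They used this to build linear systems that are not conjugate to self-similar ones, and later to study Fourier decay \cite{ABRS2}. We make one such modification for each word of a \emph{fixed} length $\ell$. The velocity of a point under these finitely many modifications records the subwords of length $\ell$ in its coding. Our main new observation is that these velocities satisfy very few positive linear relations, at every scale (Proposition \ref{count}). A single finite-dimensional family therefore behaves as if it supplied fresh randomness at all scales. Since $\ell$ is fixed, the bumps can be replaced by polynomials.

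Several other ingredients are borrowed. Random translations of cylinders appear in \cite{MY}, and Section \ref{sec:stable} is a version of the recurrent compact set criterion from that paper. Obtaining a continuous density from large deviations and a union bound is in the spirit of Shmerkin--Suomala \cite{SS}. Bounding even moments by counting additive relations is Rudin's method \cite{Ru}.

Some problems remain. We do not settle the affine conjecture for large ratios, for example for pairs of central Cantor sets, because our argument needs many parameters. We also do not address the bound in \cite{MY} on the dimension of the set of unstable translations.

\subsection{Organization of the paper}
Section \ref{sec:pre} reduces the problem to increasing IFSs and sets up the renormalization. Section \ref{sec:gaps} contains the key construction and the counting estimate. In Section \ref{sec:dens} we obtain continuous densities, and from them stable intersections. Theorem \ref{A} and Corollary \ref{B} are proved in Section \ref{sec:A}, and Theorem \ref{C} in Section \ref{sec:C}.

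\section{Preliminaries}\label{sec:pre}

\subsection{Distortion and subsystems}
For a path $w=e_1\cdots e_n$ let $F_w=f_{e_1}\circ\dots\circ f_{e_n}$, let $K_w$ be its image, and let $r_w=|K_w|$. The intervals of two paths are disjoint unless one path is a prefix of the other. We use the following standard facts \cite[Chapter 4]{PT}. The functions $\log|F_w'|$ are $\alpha$-H\"older, uniformly in $w$. The Hausdorff and box dimensions of $X_\Phi$ agree, lie in $(0,1)$, and depend continuously on $\Phi$. Finally, by Bowen's formula, $\sum_{|w|=n}r_w^\kappa$ grows exponentially if $\kappa<\dim X_\Phi$ and decays exponentially if $\kappa>\dim X_\Phi$.

The next lemma uses the marker device familiar from synchronizing codes \cite{Gi}.

\begin{lem}\label{sub}
Let $0<\kappa<\dim X_\Phi$ and let $o$ be a vertex. There are a finite set $\A$ of loops at $o$, all of the same length, and a positive probability vector $(q_i)_{i\in\A}$ such that:
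\begin{enumerate}
\item $F_i'>0$ and $q_i<\min(F_i')^\kappa$ for every $i\in\A$;
\item the elements of $\A$ have a common prefix, the \emph{marker}, which occurs in a concatenation of elements of $\A$ only at the beginnings of these elements.
\end{enumerate}
\end{lem}

\begin{proof}
By Bowen's formula and aperiodicity, the sum of $\min|F_u'|^\kappa$ over the loops $u$ of length $n$ at $o$ grows exponentially. Each term is at most $1$. Take a large prime $n$ and such a loop $u_0$ which is not a repetition of a single edge. Then $u_0$ differs from its non-trivial cyclic shifts. Discard $u_0$ and its cyclic shifts. Among the remaining loops there is a set $\mathcal L$ on which $F_u'$ has constant sign and $\sum_{\mathcal L}\min|F_u'|^\kappa\ge2$. For a large even $m$ let
$$\A=\{u_0u_0u_1\cdots u_m:\ u_1,\dots,u_m\in\mathcal L\}.$$
Then $F_i'>0$ and $\sum_i\min(F_i')^\kappa>1$. Normalizing these weights gives (1).

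The marker is $u_0u_0$. Cut a concatenation into consecutive blocks of length $n$. An occurrence of the marker that is not aligned with the blocks covers a whole block. That block would be a non-trivial cyclic shift of $u_0$, which is impossible. An aligned occurrence is at the beginning of an element of $\A$, since $u_0\notin\mathcal L$.
\end{proof}

We call the IFS $\{F_i\}_{i\in\A}$ a \emph{subsystem}, and identify $J_o$ with $[0,1]$ by an affine map. Property (1) persists under $C^1$-small perturbations of $\Phi$.

\subsection{Configurations}\label{sec:conf}
Until the end of Section \ref{sec:dens} we work with two IFSs $\{f_i\}_{i\in\A}$ and $\{g_j\}_{j\in\mathcal B}$ on $[0,1]$, with disjoint images and $0<\lambda_-\le f_i',g_j'\le\lambda<1$. Words are now taken in the alphabets $\A$ and $\mathcal B$. For the first IFS we keep the notation $F_w,K_w,r_w$. For the second we write $G_z$ for the compositions and $\varrho_z$ for the lengths. The points coded by $a\in\A^\N$ and $b\in\mathcal B^\N$ are $x_a$ and $y_b$. The shift is $\sigma$, the prefix of length $k$ of $a$ is $a|k$, and $[w]$ is the set of sequences that begin with $w$. We are given Bernoulli measures $\mu,\nu$ on the two sequence spaces with
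\begin{equation}\label{frost}
\mu[w]\le r_w^\kappa,\qquad \nu[z]\le\varrho_z^{\kappa'},\qquad \kappa+\kappa'=1+\gamma,\quad 0<\gamma\le1.
\end{equation}
For $0<r<1$ let $\W(r)$ be the set of words $v$ that are minimal, in the prefix order, subject to $r_v\le r$. Their cylinders partition $\A^\N$, and $r_v\asymp r$. Define $\W'(r)$ in the same way for the second IFS.

The \emph{shape} of a monotone map $F$ on $[0,1]$ is $\bar F=(F-F(0))/(F(1)-F(0))$. By bounded distortion, $\bar F_w'\asymp1$. Moreover, if $w^*$ is the suffix of $w$ of length $n$ and $h$ is a $C^{1+\alpha}$ embedding, then
\begin{equation}\label{suffix}
\big\|\overline{h\circ F_w}-\bar F_{w^*}\big\|_\infty\le C\lambda^{\alpha n}.
\end{equation}
Indeed, the map applied after $F_{w^*}$ has distortion $O(\lambda^{\alpha n})$ on $K_{w^*}$. Here $C$ depends only on $\lambda$ and on the H\"older constants of $\log|h'|$ and $\log f_i'$.

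A \emph{configuration} is a triple $c=(w,z,s)$ with $s\ne0$. Let $m_c$ be the law of
$$\bar F_w(x_a)-s\,\bar G_z(y_b)$$
under $\mu\times\nu$. Let $r<\min(1,|s|)$, $v\in\W(r)$ and $u\in\W'(r/|s|)$. Put
$$L_v=\frac{r_{wv}}{r_w},\qquad s'=\frac{s\,\varrho_{zu}}{\varrho_zL_v},\qquad d_{v,u}=\bar F_w(F_v(0))-s\,\bar G_z(G_u(0)),$$
and $c(v,u)=(wv,zu,s')$. Conditioning on $[v]\times[u]$ gives
\begin{equation}\label{renorm}
m_c=\sum_{v,u}\mu[v]\,\nu[u]\;m_{v,u},
\end{equation}
where $m_{v,u}$ is the image of $m_{c(v,u)}$ under $y\mapsto d_{v,u}+L_vy$. By bounded distortion there is $S_0\ge2$, independent of $c$ and $r$, such that $L_v/r$ and $|s'|$ lie in $[1/S_0,S_0]$. In particular, $m_{v,u}$ is supported in an interval of length at most $2S_0^2r$. We enlarge $S_0$ so that also $\varrho_{zj}\ge2\varrho_z/S_0$ for all words $z$ and letters $j$. From now on we only consider configurations with
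$$1/S\le|s|\le S,\qquad\text{where } S=2S_0.$$

\subsection{Dependence on parameters}
A \emph{family} is an IFS $\{f_i^t\}$ as above, depending on $t$ in a closed ball $B\subset\R^d$, with $f_i^t(y)$ jointly $C^3$ in $(t,y)$. The second IFS, the measures $\mu,\nu$, and the constants of Section \ref{sec:conf} do not depend on $t$. We often omit $t$ from the notation. Define
$$\pi_{w,a}(t)=\bar F_w^t(x_a(t)),\qquad\Gamma_{w,a}=\nabla_t\pi_{w,a},\qquad\Gamma_a=\nabla_tx_a.$$

\begin{lem}\label{param}
The following bounds hold uniformly in $t$, in the words $w,v$, and in the sequences $a,a'$:
\begin{enumerate}
\item $\nabla_t\bar F_w$ is bounded in $C^2([0,1])$;
\item $|\Gamma_{w,a}|\lesssim1$ and $|\nabla_t^2\pi_{w,a}|\lesssim(1+|w|)^2$;
\item $|\Gamma_{w,a}-\Gamma_{w,a'}|\lesssim(1+|v|)\,r_v$ if $a,a'\in[v]$.
\end{enumerate}
Moreover, $F_w''/F_w'$ and $F_w'''/F_w'$ are bounded in terms of $\lambda_-$, $\lambda$ and the $C^3$ norms of the $f_i$ alone, and
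\begin{equation}\label{gamma}
\Gamma_{w,a}=(\nabla_t\bar F_w)(x_a)+\bar F_w'(x_a)\,\Gamma_a,\qquad
\Gamma_a=\sum_{k\ge0}F_{a|k}'(x_{\sigma^ka})\,(\nabla_tf_{a_{k+1}})(x_{\sigma^{k+1}a}).
\end{equation}
\end{lem}

\begin{proof}
Compute $F_w(y)$ by the recursion $Y_0=y$, $Y_n=f_{i_n}(Y_{n-1})$. For a multi-index $\beta$ in $(t,y)$ with $1\le|\beta|\le3$, the derivative $\partial^\beta Y_n$ equals $f_{i_n}'(Y_{n-1})\,\partial^\beta Y_{n-1}$ plus terms that involve only lower derivatives of $Y_{n-1}$. Since $f_i'\le\lambda<1$, induction on $|\beta|$ bounds all of these uniformly in $n$. So $x_a=\lim F_{a|n}(0)$ is $C^2$ in $t$, with uniform bounds. Iterating the derivative of $x_a=f_{a_1}(x_{\sigma a})$ gives \eqref{gamma}.

Next, $\log F_w'=\sum_n\log f_{i_n}'(Y_{n-1})$ has first and second derivatives of size $O(|w|)$. In particular, $\partial_yY_n\le\lambda^n$ has first derivatives of size $O(n\lambda^n)$. Hence
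$$U=\partial_y\log F_w'=\sum_n(\log f_{i_n}')'(Y_{n-1})\,\partial_yY_{n-1}$$
is bounded in $C^1$ as a function of $(t,y)$. With $t$ frozen, this gives the bounds on $F_w''/F_w'$ and $F_w'''/F_w'$. The function $\bar F_w'$ is $\exp\int_0^yU$, normalized to have integral one. This gives (1) and the first bound in (2). The second bound in (2) follows from $\bar F_w'=F_w'/\int_0^1F_w'$.

For (3), let $n=|v|$. Then $\Gamma_a=(\nabla_tF_v)(x_{\sigma^na})+F_v'(x_{\sigma^na})\,\Gamma_{\sigma^na}$ and $|\partial_y\nabla_tF_v|\lesssim nr_v$. So (3) holds for $\Gamma_a$, and then for $\Gamma_{w,a}$ by \eqref{gamma}.
\end{proof}

\section{Perturbations of the gaps}\label{sec:gaps}

\subsection{Separating families}
Let $E_\ell=\R^{\A^\ell}$, with the $\ell^1$ norm and the standard basis $(\mathbf e_u)$. The following property says that, up to a few directions, the velocity of a point reveals the next $\ell$ letters of its coding.

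\begin{defn}\label{sep}
A family is \emph{$(\ell,\eps)$-separating} if $r_{vu}\le\eps r_v$ for all words $v$ and all $u\in\A^\ell$, and if there are $r_0\in(0,1)$ and a linear map $\Lambda:\R^d\to E_\ell$ with the following property. For all $t,w,v$ with $r_v\le r_0$ there is a subspace $W_v\subset E_\ell$ of dimension at most $4$ such that every $a\in[v]$ admits a vector $Z\in E_\ell$ satisfying:
\begin{enumerate}[(i)]
\item the coordinates of $Z$ are non-negative, and at most $2\ell$ of them are non-zero;
\item the coordinate of $Z$ indexed by $a_{|v|+1}\cdots a_{|v|+\ell}$ is at least $r_v$;
\item $\dist(\Lambda\Gamma_{w,a}-Z,\,W_v)\le\eps r_v$.
\end{enumerate}
\end{defn}

\subsection{The key construction}
Let $\Phi$ be a $C^3$ regular Cantor system with a subsystem $f_i=F_i$, $i\in\A$, given by Lemma \ref{sub}. Let $\mathcal N_0$ be a small bounded $C^3$ neighbourhood of $\Phi$.

\begin{prop}\label{key}
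There is $C_0$ such that for every $\ell\ge2$ there are a neighbourhood $\mathcal N\subset\mathcal N_0$ of $\Phi$ and a space $V$, of either type in Theorem \ref{A}, with the following property. If $\Phi_1\in\mathcal N$ and $B\subset V$ is a closed ball with $\Phi_1+B\subset\mathcal N$, then the subsystems of $\Phi_1+P$, $P\in B$, form a $(\ell,C_0\lambda^\ell)$-separating family.
\end{prop}

\begin{proof}
We first build the perturbations. Regard $u\in\A^\ell$ as a path $eu^*$ in the original graph, with first edge $e$. Let $P^u_e$ be a smooth function that equals $1$ near $K_{u^*}$ and vanishes near $K_\omega$, for every path $\omega$ that is no longer than $u^*$ and is not a prefix of $u^*$. Let the other components of $P^u$ be zero. Thus $(P_e^u)'$ is supported in the gaps, as in \cite{ABRS}. All of this remains true for the systems in a small neighbourhood $\mathcal N$ of $\Phi$.

For a system in $\mathcal N$ and $i=e_1\cdots e_m\in\A$, the derivative of $f_i(y)$ in the direction $P^u$ is
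\begin{equation}\label{var}
\psi_i^u(y)=\sum_{k=0}^{m-1}F'_{e_1\cdots e_k}\big(F_{e_{k+1}\cdots e_m}(y)\big)\;P^u_{e_{k+1}}\big(F_{e_{k+2}\cdots e_m}(y)\big).
\end{equation}
Let $y\in K_{v}$ with $v\in\A^{\ell-1}$. The $k$-th term vanishes unless the path $e_{k+1}\cdots e_mv$ is a prefix of $u$. In that case the path begins with the marker, so $k=0$ and $iv=u$, and the term equals $1$. Hence the map $\psi_i=(\psi_i^u)_u:[0,1]\to E_\ell$ equals $\mathbf e_{iv}$ on $K_v$.

For type b., let $V$ be the span of the $P^u$. For type a., replace the $P^u$ by polynomials that are very close to them in $C^2$, and let $D$ be at least their degree. By \eqref{var}, in both cases we have throughout $\mathcal N$
\begin{equation}\label{test}
\|\psi_i-\mathbf e_{iv}\|_{C^2(K_v)}\le(\lambda\lambda_-)^\ell\qquad\text{for all } i\in\A,\ v\in\A^{\ell-1}.
\end{equation}

We now check Definition \ref{sep}. In the rest of the proof, implicit constants depend only on $\mathcal N_0$, and not on $\ell$. Identify $V$ with $\R^d$ and put $\Lambda_0\zeta=(\zeta\cdot P^u)_u$. By \eqref{gamma},
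$$\Lambda_0\Gamma_a=\sum_{k\ge0}T_k,\qquad T_k=F'_{a|k}(x_{\sigma^ka})\,\psi_{a_{k+1}}(x_{\sigma^{k+1}a}).$$
Let $v$ be a word of length $n\ge\ell$ and let $a\in[v]$. We split the sum into three ranges.

\emph{The range $k\le n-\ell$.} Here $T_k$ is a function of $x=x_a\in K_v$. Namely, $T_k=H_k(y(x))$, where
$$y(x)=F_{v|k}^{-1}(x)\in K_{\sigma^kv},\qquad H_k=F'_{v|k}\cdot\big(\psi_{v_{k+1}}\circ f_{v_{k+1}}^{-1}\big).$$
By \eqref{test} and Lemma \ref{param}, the $C^2$ norm of $H_k$ on $K_{\sigma^kv}$ is $O(r_{v|k})$, while $|y'|\lesssim r_{v|k}^{-1}$ and $|y''|\lesssim r_{v|k}^{-2}$. So the second derivative of $T_k$ in $x$ is $O(r_{v|k}^{-1})$. On $K_v$, therefore, $T_k$ differs from an affine function of $x$ by $O(r_v^2/r_{v|k})=O(\lambda^{n-k}r_v)$. The sum over this range is $\mathbf a_v+x_a\mathbf b_v+O(\lambda^\ell r_v)$, for vectors $\mathbf a_v,\mathbf b_v$ that do not depend on $a$.

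\emph{The range $n-\ell<k\le n+\ell$.} The weights $F'_{a|k}$ add up to $O(\lambda_-^{-\ell}r_v)$. By \eqref{test}, the sum over this range is $Z_0+O(\lambda^\ell r_v)$, where
$$Z_0=\sum_{n-\ell<k\le n+\ell}F'_{a|k}(x_{\sigma^ka})\;\mathbf e_{a_{k+1}\cdots a_{k+\ell}}.$$
This vector satisfies (i). The term $k=n$ shows that the coordinate in (ii) is $\gtrsim r_v$.

\emph{The range $k>n+\ell$.} These terms add up to $O(\lambda^\ell r_v)$.

Finally, by Lemma \ref{param}(1), the function $\Lambda_0\nabla_t\bar F_w$ differs on $K_v$ from an affine function $\mathbf a'_v+x\mathbf b'_v$ by at most $C'r_v^2$. The constant $C'$ may depend on $\ell$, $V$ and $B$. Choose $r_0$ so small that $C'r_0\le\lambda^\ell$ and that $r_v\le r_0$ forces $n\ge\ell$. Let $W_v$ be spanned by $\mathbf a_v,\mathbf b_v,\mathbf a_v',\mathbf b_v'$. By \eqref{gamma},
$$\dist\big(\Lambda_0\Gamma_{w,a}-\bar F_w'(x_a)Z_0,\ W_v\big)\lesssim\lambda^\ell r_v.$$
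Since $\bar F_w'\asymp1$, we may take $\Lambda=C_1\Lambda_0$ and $Z=C_1\bar F_w'(x_a)Z_0$, with $C_1$ depending only on $\mathcal N_0$. The bound $r_{vu}\lesssim\lambda^\ell r_v$ is bounded distortion.
\end{proof}

\subsection{Counting resonances}

\begin{lem}\label{sparse}
Let $\mathcal Z$ be a set of vectors, each with at most $m$ non-zero coordinates and at $\ell^1$ distance less than $1$ from a fixed subspace $W$ of dimension at most $R$. Then at most $2mR$ indices $u$ satisfy $Z_u\ge1$ for some $Z\in\mathcal Z$.
\end{lem}

\begin{proof}
Let $I$ be the set of these indices, and for $u\in I$ choose $Z^u\in\mathcal Z$ with $Z^u_u\ge1$. Join distinct $u,u'\in I$ if $Z^u_{u'}\ne0$ or $Z^{u'}_u\ne0$. This graph has at most $(m-1)|I|$ edges. By Tur\'an's theorem it has an independent set $I_0$ with $|I_0|\ge|I|/(2m)$. Choose $Y^u\in W$ with $\|Y^u-Z^u\|_1<1$. The matrix $(Y^u_{u'})_{u,u'\in I_0}$ is strictly diagonally dominant, hence invertible. So $|I_0|\le R$.
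\end{proof}

\begin{prop}\label{count}
Let $p\ge1$ and suppose that the family is $(\ell,\eps)$-separating with $\eps\le(20p^2\ell)^{-p}$. Fix $t$, $w$, a subspace $W\subset\R^d$ of dimension at most $p$, and $0<r\le\rho<1$. Call $(a^1,\dots,a^p)$ \emph{resonant} if
$$\dist\Big(\sum_{j=1}^p\theta_j\Gamma_{w,a^j},\,W\Big)\le\rho\qquad\text{for some }\theta_1,\dots,\theta_p\in[\tfrac12,2].$$
Then at most $C(\rho/r)^p\rho^{-1}$ of the products $[v_1]\times\dots\times[v_p]$ with $v_j\in\W(r)$ contain a resonant tuple. The constant $C$ does not depend on $t,w,W,r,\rho$.
\end{prop}

\begin{proof}
We reveal a resonant tuple in stages, starting from its prefixes in $\W(r_0)$, for which there are boundedly many choices. Put $C_2=\max(1,4\|\Lambda\|)$.

Suppose that prefixes $v_1,\dots,v_p$ are known. Let $\delta=\max_jr_{v_j}$, and let $j_*$ be the first index attaining the maximum. Stop if $\delta<C_2\rho$. Otherwise, take any resonant tuple with these prefixes, let $Z^j$ be the vector that Definition \ref{sep} attaches to $a^j\in[v_j]$, and put $Z=\sum_j\theta_jZ^j$. This vector has at most $2\ell p$ non-zero coordinates. Its distance from the subspace $\Lambda W+\sum_jW_{v_j}$, of dimension at most $5p$, is at most
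$$2p\eps\delta+\|\Lambda\|\rho<\delta/2.$$
All the $Z^j$ are non-negative, so the coordinate of $Z$ indexed by the next $\ell$ letters of $a^{j_*}$ is at least $\delta/2$. By Lemma \ref{sparse}, applied to the vectors $2Z/\delta$, there are at most $20p^2\ell$ possibilities for these letters. Append them to $v_{j_*}$ and repeat.

A prefix is extended only while $r_{v_j}\ge\rho$, and each extension multiplies $r_{v_j}$ by at most $\eps$. So each prefix is extended at most $n=1+\log\rho/\log\eps$ times. The number of possible final tuples is therefore
$$\lesssim(20p^2\ell)^{pn}\le\eps^{-n}=\eps^{-1}\rho^{-1}.$$
Each final prefix has $r_{v_j}<C_2\rho$. By comparing lengths, its cylinder meets $O(\rho/r)$ cylinders from $\W(r)$.
\end{proof}

\section{Continuous densities and stable intersections}\label{sec:dens}

\subsection{Continuous densities}
We use the convention $\hat\varphi(\xi)=\int\varphi(x)e^{-ix\xi}dx$, and write $\varphi_T(x)=T\varphi(Tx)$. Fix $\varphi$ such that $\hat\varphi$ is smooth, real, supported in $[\frac12,2]$, and satisfies $\sum_{n\in\mathbb Z}\hat\varphi(2^{-n}\xi)=1$ for $\xi>0$. There is a Schwartz function $\varphi^0$ such that every probability measure $m$ satisfies, as a distribution,
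\begin{equation}\label{LP}
m=m*\varphi^0+2\operatorname{Re}\sum_{n\ge1}m*\varphi_{2^n}.
\end{equation}
For $T,R\ge1$ define
$$\Delta(T)=\sup_c\|m_c*\varphi_T\|_\infty,\qquad N(R)=\sup_{c,x}\,R\;m_c\big([x-\tfrac1R,x+\tfrac1R]\big).$$
The supports of the $m_c$ have bounded length, so $1\lesssim N(R)\le R$. Take a Schwartz function $\chi\ge0$ with $\chi\ge1$ on the unit ball and $\hat\chi$ supported in the unit ball. Convolving \eqref{LP} with $\chi_R$ gives
\begin{equation}\label{ND}
N(R)\lesssim1+\sum_{2\le2^n\le2R}\Delta(2^n).
\end{equation}

The supremum defining $\Delta(T)$ can be reduced to polynomially many terms. Replace $w$ and $z$ by their suffixes of length $\lceil A_1\log T\rceil$, if they are longer, and move $s$ and $x$ to nets of mesh $T^{-3}$. By \eqref{suffix}, for a suitable $A_1$ this moves the argument of $\varphi_T$ by $O(T^{-3})$, and $|\varphi_T'|\lesssim T^2$. Also, $m_c*\varphi_T(x)=O(1/T)$ for $|x|\ge S+2$. Hence there is a set $\mathcal E_T$ of pairs $(c,x)$, independent of $t$ and with words of length $O(\log T)$, such that
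\begin{equation}\label{net}
\#\mathcal E_T\lesssim T^A,\qquad\Delta(T)\le\max_{(c,x)\in\mathcal E_T}|m_c*\varphi_T(x)|+O(1/T).
\end{equation}
The exponent $A$ depends only on $\alpha$, $\lambda$ and the sizes of the alphabets. If both IFSs are affine, every shape is the identity and we may take $A=6$.

\begin{prop}\label{dens}
Let $p$ be an integer with $p\gamma\ge16A+20$, and suppose that the family is $(\ell,\eps)$-separating with $\eps\le(20p^2\ell)^{-p}$. Then $\sum_n\Delta(2^n)<\infty$ for Lebesgue almost every $t\in B$.
\end{prop}

The proof relies on the following claim.

\begin{cl}\label{step}
There is $C$ such that for every large $T$, and all $t\in B$ outside a set of measure at most $C/T$,
\begin{equation}\label{rec}
\Delta(T)\le C\,T^{-\gamma/32}\,N(T^{1/4})\,N(T^{3/4}).
\end{equation}
\end{cl}

\begin{proof}[Proof of Proposition \ref{dens} assuming Claim \ref{step}]
By Borel--Cantelli, for almost every $t$ the bound \eqref{rec} holds for all large $T=2^n$. Fix such a $t$ and let $\beta=\limsup_{R\to\infty}\log N(R)/\log R\in[0,1]$. Then $\Delta(T)\lesssim T^{\beta-\gamma/64}$ for $T=2^n$. By \eqref{ND}, $\beta\le\max(0,\beta-\gamma/64)$. So $\beta=0$, and $\Delta(2^n)$ decays exponentially.
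\end{proof}

\begin{proof}[Proof of Claim \ref{step}]
Put
$$r=T^{-1/4},\qquad\rho=r^{1-\gamma/2},\qquad\tau=\frac1{T\rho}\le T^{-3/4},\qquad Q=N(1/r)\,N(Tr).$$
Fix $t_0\in B$ and consider $t\in B$ with $|t-t_0|\le\tau$. By Lemma \ref{param}(2), each $\pi_{w,a}$ moves by $O(\tau)$, so the values of $Q$ at $t$ and at $t_0$ are comparable. Below, all objects are taken at $t_0$ unless $t$ is displayed. Fix $(c,x)\in\mathcal E_T$ with $c=(w,z,s)$, and decompose $m_c$ at scale $r$ as in \eqref{renorm}.

\smallskip\noindent\textbf{Step 1: the size of the pieces.}
Call $(v,u)$ \emph{near} if the support of $m_{v,u}$ comes within distance $r$ of $x$. Put
$$b_v=r^{-1}N(Tr)\sum_{u:\,(v,u)\text{ near}}\mu[v]\,\nu[u].$$
The intervals $s\bar G_z(G_u[0,1])$ are disjoint and have length $\asymp r$. So each $v$ belongs to boundedly many near pairs, and \eqref{frost} gives $b_v\lesssim r^\gamma N(Tr)$. All near pieces are supported within $O(r)$ of $x$, so their total mass is $O(rN(1/r))$. Thus
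\begin{equation}\label{bv}
\sum_vb_v\lesssim Q,\qquad\sum_vb_v^2\lesssim r^\gamma Q^2.
\end{equation}
Let $\Theta(y)=(1+|y|)^{-2}$. Rescaling by $L_v\asymp r$ gives
\begin{equation}\label{theta}
\|m_{v,u}*\Theta_T\|_\infty=L_v^{-1}\|m_{c(v,u)}*\Theta_{TL_v}\|_\infty\lesssim r^{-1}N(Tr).
\end{equation}
Consequently, the function
$$\zeta_v(y)=\sum_{u:\,(v,u)\text{ near}}\mu[v]\,\nu[u]\;(m_{v,u}*\varphi_T)(x-y)$$
satisfies $\|\zeta_v\|_\infty\lesssim b_v$. It is an absolutely convergent superposition of the exponentials $e^{-i\xi y}$ with $\xi\in[T/2,2T]$.

\smallskip\noindent\textbf{Step 2: linearization.}
For each $v\in\W(r)$ choose $a(v)\in[v]$ and put $\Gamma^v=\Gamma_{w,a(v)}$. Both $|w|$ and $|v|$ are $O(\log T)$. So for $a\in[v]$, Lemma \ref{param} gives
$$\big|\pi_{w,a}(t)-\pi_{w,a}(t_0)-\Gamma^v\cdot(t-t_0)\big|\lesssim(\log T)^2(\tau^2+\tau r)\lesssim(\log T)^2\,r^{\gamma/2}/T.$$
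We insert this into
$$m_c^t*\varphi_T(x)=\iint\varphi_T\big(x-\pi_{w,a}(t)+s\bar G_z(y_b)\big)\,d\mu(a)\,d\nu(b).$$
On the pairs that are not near, the argument of $\varphi_T$ has modulus at least $r/2$, so they contribute $O(T(Tr)^{-3})=O(1/T)$. On the near pairs we use the inequality $|\varphi_T(y+y')-\varphi_T(y)|\lesssim T|y'|\,\Theta_T(y)$, valid for $|y'|\le1/T$, together with \eqref{theta} and \eqref{bv}. This yields
\begin{equation}\label{lin}
m_c^t*\varphi_T(x)=\Sigma(t-t_0)+O(r^{\gamma/8}Q),\qquad\text{where }\ \Sigma(t')=\sum_v\zeta_v(\Gamma^v\cdot t').
\end{equation}

\smallskip\noindent\textbf{Step 3: the moment bound.}
Take $\chi$ as above, now on $\R^d$, and expand $\int_{\R^d}|\Sigma(t')|^{2p}\chi(t'/\tau)\,dt'$ as a sum over $\mathbf v,\mathbf v'\in\W(r)^p$. Since $\hat\chi$ is supported in the unit ball, the term $(\mathbf v,\mathbf v')$ vanishes unless
$$\Big|\sum_{j=1}^p\xi_j\Gamma^{v_j}-\sum_{j=1}^p\xi_j'\Gamma^{v_j'}\Big|\le\frac1\tau=T\rho\qquad\text{for some }\xi_j,\xi_j'\in[T/2,2T].$$
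This relation between $\mathbf v$ and $\mathbf v'$ is symmetric. Apply Proposition \ref{count} with $W$ spanned by the $\Gamma^{v_j}$. It shows that each $\mathbf v$ is related to at most $C(\rho/r)^p\rho^{-1}\le Cr^{-p\gamma/2-1}$ tuples $\mathbf v'$. Each surviving term is at most a constant times
$$\tau^d\prod_jb_{v_j}b_{v_j'}\le\frac{\tau^d}2\Big(\prod_jb_{v_j}^2+\prod_jb_{v_j'}^2\Big).$$
By \eqref{bv},
$$\int_{|t'|\le\tau}|\Sigma(t')|^{2p}\,dt'\lesssim\tau^d\,r^{-p\gamma/2-1}\Big(\sum_vb_v^2\Big)^p\lesssim\tau^d\,r^{p\gamma/2-1}Q^{2p}.$$
Hence $|\Sigma|\le r^{\gamma/8}Q$ on this ball, outside a set of measure $O(\tau^dr^{p\gamma/4-1})$. By the choice of $p$, this measure is $O(\tau^dT^{-A-1})$.

Now take the union over $\mathcal E_T$. By \eqref{net} and \eqref{lin}, the bound \eqref{rec} holds for $|t-t_0|\le\tau$ outside a set of measure $O(\tau^d/T)$. Since $O(\tau^{-d})$ such balls cover $B$, the claim follows.
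\end{proof}

\subsection{Stable intersections}\label{sec:stable}
Here the two IFSs are fixed. We denote them by $\Phi,\Psi$ and their attractors by $X,Y$.

\begin{prop}\label{stable}
Suppose that $\sum_n\Delta(2^n)<\infty$. Then for all $C^{1+\alpha}$ embeddings $h,k$ of $[0,1]$ there is $x\in\R$ such that $h(X)$ and $k(Y)+x$ intersect stably.
\end{prop}

\begin{proof}
The series \eqref{LP} for $m_c$ converges uniformly in $c=(w,z,s)$ and in the variable $\xi\in\R$. Each term is Lipschitz in $(s,\xi)$, uniformly in $(w,z)$. So $m_c$ has a density $D_c$, and the functions $(s,\xi)\mapsto D_{(w,z,s)}(\xi)$ are uniformly equicontinuous.

Put $\theta=1/(16S_0^3)$. Fix $r<1/S$ so small that every $D_c$ varies by at most $\theta$ over distances $2S_0^2r$. By \eqref{renorm},
$$D_c(\xi)=\sum_{v,u}\mu[v]\,\nu[u]\,L_v^{-1}D_{c(v,u)}(\xi'),\qquad\xi'=\frac{\xi-d_{v,u}}{L_v}.$$
Suppose that $D_c(\xi)\ge\theta$. The pieces that contribute to this sum are supported within $2S_0^2r$ of $\xi$, so their total mass is at most $8S_0^2rD_c(\xi)$. Since $L_v^{-1}\le S_0/r$, we conclude that
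\begin{equation}\label{recur}
D_c(\xi)\ge\theta\quad\Longrightarrow\quad D_{c(v,u)}(\xi')\ge2\theta\ \text{ for some }v,u.
\end{equation}
The words $v,u$ are non-empty and of bounded length, and $|s'|\in[1/S_0,S_0]$.

Now consider data $\mathcal D=(\tilde\Phi,\tilde\Psi,\tilde h,\tilde k)$ and words $w,z$. Write
$$\tilde h\circ\tilde F_w=a_1+b_1\phi,\qquad\tilde k\circ\tilde G_z=a_2+b_2\psi,$$
where $\phi,\psi$ are the shapes of these maps. The \emph{relative position} of $(w,z)$ is $(s,\xi)=(b_2/b_1,\,(a_2-a_1)/b_1)$. Call $(w,z)$ \emph{good for} $\mathcal D$ if $1/S<|s|<S$ and $D_{(w,z,s)}(\xi)>\theta$, where $D$ is still the density of the unperturbed systems. For fixed $w,z$ this is a $C^1$-open condition on $\mathcal D$. It implies that $\xi\in[0,1]-s[0,1]$, which means that the images of $\tilde h\circ\tilde F_w$ and $\tilde k\circ\tilde G_z$ meet.

\begin{cl}\label{iterate}
For every $M$ there are $n_0$ and $\eps_0>0$ with the following property. Let $\mathcal D$ be $\eps_0$-close in $C^1$ to $(\Phi,\Psi,h,k+x)$ for some $x$, with H\"older constants at most $M$. If $(w,z)$ is good for $\mathcal D$ and $|w|,|z|\ge n_0$, then $(wv,zu)$ is good for $\mathcal D$ for some non-empty $v,u$.
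\end{cl}

To prove the claim, choose $v,u$ by \eqref{recur} for $c=(w,z,s)$. The relative position of $(wv,zu)$ is
$$\Big(s\,\frac{q_1-q_0}{p_1-p_0},\ \frac{\xi-p_0+sq_0}{p_1-p_0}\Big),\qquad\text{where } p_\iota=\phi(\tilde F_v(\iota)),\ \ q_\iota=\psi(\tilde G_u(\iota)).$$
If we use the values $\bar F_w(F_v(\iota))$ and $\bar G_z(G_u(\iota))$ instead, this expression is exactly $(s',\xi')$, and its denominator is at least $r/S_0$. Apply \eqref{suffix} to both the perturbed and the unperturbed maps, with suffixes of length $n_0$. There are finitely many such suffixes. So if we take $n_0$ large and then $\eps_0$ small, $\phi$ and $\psi$ are as close as we wish to $\bar F_w$ and $\bar G_z$, uniformly in $w,z$. As $v,u$ range over a finite set and $s,\xi$ are bounded, the relative position of $(wv,zu)$ is then as close as we wish to $(s',\xi')$. The claim follows from \eqref{recur} and equicontinuity.

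\smallskip
Apply the claim first with a value of $M$ that is valid for the unperturbed data. Take a very long word $w$. Extend a word $z$ letter by letter until, for the first time, the image of $k\circ G_z$ is no longer than that of $h\circ F_w$. Then $|w|,|z|\ge n_0$, and $|s|\in[1/S_0,1]$ by the choice of $S_0$. The probability density $D_{(w,z,s)}$ is supported in an interval of length at most $2$, so it exceeds $\theta$ somewhere. We can therefore choose $x$ such that $(w,z)$ is good for $\mathcal D_0=(\Phi,\Psi,h,k+x)$. By Claim \ref{iterate}, $\mathcal D_0$ has good pairs in which both words are arbitrarily long.

Finally, let $M$ be arbitrary, and choose a good pair for $\mathcal D_0$ with both words longer than $n_0(M)$. It is good for all $\mathcal D$ close enough to $\mathcal D_0$ in $C^1$. If $\mathcal D$ also has H\"older constants at most $M$, Claim \ref{iterate} produces two nested sequences of cylinder intervals which meet at every stage. They shrink to a point of $\tilde h(X_{\tilde\Phi})\cap\tilde k(X_{\tilde\Psi})$.
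\end{proof}

\begin{cor}\label{SI}
If two regular Cantor systems $\Phi,\Psi$ have subsystems with $\sum_n\Delta(2^n)<\infty$, then they have property (SI).
\end{cor}

\begin{proof}
Let $h,k$ be embeddings, $x_0\in X_\Phi$ and $y_0\in X_\Psi$. By strong connectivity there are paths $w_0,z_0$, ending at the base vertices of the subsystems, whose intervals lie as close as we wish to $x_0$ and $y_0$. Apply Proposition \ref{stable} to $h\circ F_{w_0}$ and $k\circ G_{z_0}$. Finite compositions preserve both $C^1$-closeness and bounds on H\"older constants. So the resulting $x$ is a stable translation for $h(X_\Phi)$ and $k(X_\Psi)$. It is as close as we wish to $h(x_0)-k(y_0)$.
\end{proof}

\section{On the proof of Theorem \ref{A}}\label{sec:A}

\begin{proof}[Proof of Theorem \ref{A}]
Choose $0<\kappa<\dim X_\Phi$ and $0<\kappa'<\dim X_\Psi$ with $\gamma=\kappa+\kappa'-1>0$. Lemma \ref{sub} gives subsystems of $\Phi$ and $\Psi$, and Bernoulli measures satisfying \eqref{frost}. Choose small bounded neighbourhoods $\mathcal N_0$ and $\mathcal N'$ on which \eqref{frost} persists and the constants of Section \ref{sec:conf} are uniform. This fixes $A$ in \eqref{net} and $C_0$ in Proposition \ref{key}. Next choose $p$ with $p\gamma\ge16A+20$, and then $\ell\ge2$ with
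$$C_0\lambda^\ell\le(20p^2\ell)^{-p}.$$
Let $\mathcal N$ and $V$ be given by Proposition \ref{key}, with $\mathcal N$ open.

Fix $(\Phi_1,\Psi_1)\in\mathcal N\times\mathcal N'$. The set of $P\in V$ with $\Phi_1+P\in\mathcal N$ is a countable union of closed balls. On each ball, Propositions \ref{key} and \ref{dens} give $\sum_n\Delta(2^n)<\infty$ for almost every $P$. Corollary \ref{SI} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
Let $\mathcal O$ be the interior of the set of pairs for which $X_\Phi-X_\Psi$ is null or contains an interval. Let $\mathcal F$ be its complement among the pairs of systems; this is a Borel set. The ambient spaces are separable and contain the polynomials. Countable unions of shy sets are shy, and shy sets have empty interior \cite{HSY}. So it suffices to show that every pair has a neighbourhood in which $\mathcal F$ is shy.

If $\dim X_\Phi+\dim X_\Psi<1$, the same holds nearby, and there the difference has box dimension less than one. If the sum exceeds one, note that pairs with property (SI) belong to $\mathcal O$. By Theorem \ref{A}, the set $\mathcal F\cap(\mathcal N\times\mathcal N')$ meets every translate of $V\times\{0\}$ in a Lebesgue null set, so it is shy.

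It remains to show that the pairs whose dimensions add up to exactly one form a locally shy set. Let $\delta>0$ be small. Cover $X_\Phi$ by finitely many disjoint intervals shorter than $\delta$. By Weierstrass approximation in $C^1$, there are polynomials $P_e$ with $|P_e|\le\delta$ and $P_e'/f_e'>1$ near $X_\Phi$. Along a line $\Phi_1+tP$, inside a small convex neighbourhood of $\Phi$, each coded point $x$ of the attractor moves with speed $O(\delta)$. Hence
$$\frac d{dt}\log\big|(f_e+tP_e)'(x(t))\big|\ge1-O(\delta)\ge\tfrac12,$$
where $f_e$ now denotes the maps of $\Phi_1$. By Bowen's formula, the dimension is strictly increasing in $t$. So within this neighbourhood, each line with direction $(P,0)$ contains at most one pair whose dimensions add up to one.
\end{proof}

\section{On the proof of Theorem \ref{C}}\label{sec:C}

Put $p=\lceil232/\gamma\rceil$ and $\lambda_0=\frac12(20p^2)^{-p}$. Let $f_i^t(y)=\lambda_iy+t_i$, with $t$ in a closed ball of admissible parameters, and let $\mu$ have weights $\lambda_i^\kappa$. Apply Lemma \ref{sub} to $\Psi$ with the exponent $\kappa'=1+\gamma/2-\kappa<\dim X_\Psi$. Then \eqref{frost} holds with $\gamma/2$ in place of $\gamma$. Both IFSs are affine, so $A=6$ and $p\gamma/2\ge16A+20$.

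We claim that this family is $(1,2\lambda_0)$-separating, with $\Lambda$ the identity of $\R^m=E_1$. Clearly $r_{vi}\le\lambda_0r_v$. Every shape is the identity, so by \eqref{gamma}
$$\Gamma_{w,a}=\sum_{k\ge0}r_{a|k}\,\mathbf e_{a_{k+1}}.$$
Given a word $v$ of length $n$, let $W_v$ be spanned by the sum of the terms with $k<n$, which is the same for all $a\in[v]$. Let $Z=r_v\mathbf e_{a_{n+1}}$ be the term $k=n$. The remaining terms have total norm at most $r_v\lambda_0/(1-\lambda_0)\le2\lambda_0r_v$. This proves the claim.

Since $2\lambda_0=(20p^2)^{-p}$, Proposition \ref{dens} gives $\sum_n\Delta(2^n)<\infty$ for almost every $t$ in the ball. The proof of Corollary \ref{SI} applies, with the first IFS serving as its own subsystem. Countably many balls cover the admissible parameters, so Theorem \ref{C} follows. \qed

\end{document}
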